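\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\rank}{rank}
\newcommand{\dd}{\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\G}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\tM}{\widetilde M}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Definition}{Definition}
\newtheorem{Remark}{Remark}

\title{Quadratic Integrals of Geodesic Flows\\ on Closed Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which closed orientable three-manifolds carry a real-analytic Riemannian metric whose geodesic flow has a quadratic first integral independent of the energy. They are the Seifert manifolds, the Sol manifolds, and the connected sums of lens spaces and copies of $S^2\times S^1$. In particular, no analytic metric on a closed hyperbolic three-manifold has such an integral. Neither complete integrability nor any condition on the curvature is assumed. The proof studies the operator associated with the integral along minimal geodesics and near the points where its eigenvalues collide.
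\end{abstract}

\tableofcontents

\section{Introduction}

We ask which closed three-manifolds admit a geodesic flow with an additional first integral quadratic in the momenta. How the topology of a manifold restricts the integrals of its geodesic flows is a basic question in the theory of integrable systems; see \cite[Section~1.3]{BJ} and \cite[Section~3.1]{BMMT}. We solve the problem of one quadratic integral completely for real-analytic metrics on orientable three-manifolds.

For surfaces the answer is classical. The sphere and the torus have metrics with quadratic integrals, and orientable surfaces of higher genus have none. This was proved by Kozlov \cite{Kozlov} in the analytic case and by Kolokoltsov \cite{Kol} in the smooth case.

In dimension three, one integral implies neither integrability nor separation of variables, and the known obstructions assume more. Taimanov's theorem \cite{Taimanov} and the recent preprints \cite{CJ,LLZ} on vanishing entropy require a complete set of commuting analytic integrals. Matveev's classification \cite{Matveev} concerns the special quadratic integrals that come from geodesically equivalent metrics. Vanishing theorems such as \cite{DS} assume that the metric itself has nonpositive curvature. Neither entropy nor the growth of the fundamental group obstructs a single integral, as the product of a hyperbolic surface with a circle shows. To our knowledge, the existence of one nontrivial quadratic integral had not been excluded on topological grounds for any closed three-manifold.

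Our approach comes from Akpan's work on surfaces \cite{Akpan}. There the integral is replaced by an operator field, its singularities are the collisions of eigenvalues, and local integrals are continued analytically by means of a prolongation connection. In dimension three the operator need not be Nijenhuis, so general normal forms are not available. We use minimal geodesics to reduce to situations in which the singularities can still be described.

Theorem~\ref{thm:local} describes a degenerate integral near its singular points. Theorem~\ref{thm:lines} shows that, when the fundamental group is acylindrically hyperbolic, many minimal geodesics are tangent to eigenvectors of the operator with one constant eigenvalue. Theorem~\ref{thm:rigid} deduces that the integral then comes from a Killing vector field. Theorem~\ref{thm:main} is the classification.

Several further ideas are borrowed. The use of infinitely many minimal geodesics issuing from one point is Kozlov's, and the index count in Section~\ref{sec:rigid} adapts Kolokoltsov's holomorphic differential. Lemma~\ref{lem:cal} is a version of known results on commuting Hamiltonians \cite{Bernard,Zav}. The closed transversal in Section~\ref{sec:lines} is a standard device of foliation theory; compare \cite{Plante}.

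\section{Preliminaries and Main results}

Let $(M,g)$ be a connected real-analytic Riemannian three-manifold. We identify vectors and covectors. A \emph{quadratic integral} is a function $F$ with $\{H,F\}=0$, where
\[
H(v)=\tfrac12 g(v,v),\qquad F(v)=\tfrac12 g(Kv,v)
\]
and $K$ is a self-adjoint operator field. It is \emph{trivial} if it is a constant multiple of $H$. Quadratic integrals correspond to parallel sections of an analytic connection \cite[Theorem~8]{KM}, so $K$ is analytic. In dimension two, the operator of \cite{Akpan} is a constant multiple of $(\tr K)\Id-K$.

For a vector field $a$ put $p_a(v)=g(a,v)$. Let $\pi\colon SM\to M$ be the unit tangent bundle, and let $\psi_t$ and $\varphi_s$ be the flows of the Hamiltonian fields $X_H$ and $X_F$. They commute and preserve $SM$, and
\[
\partial_s\,\pi\varphi_sv=K\varphi_sv,\qquad \varphi_s(-v)=-\varphi_{-s}v .
\]
We write $\gamma_v(t)=\pi\psi_tv$ and keep the same notation on covering spaces.

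\subsection{The associated operator near a singular point}

\begin{Definition}
A point is \emph{singular} if $K$ has a multiple eigenvalue at it, and \emph{scalar} if $K$ is a multiple of $\Id$ at it.
\end{Definition}

In the next theorem the singular points are those with $\rank K\le1$. At the other points the factorisation is elementary.

\begin{Theorem}\label{thm:local}
Suppose that $\det K\equiv0$, that $K$ has rank two somewhere, and that $K$ is indefinite wherever it has rank two. Then near every point, singular or not,
\[
F=p_a\,p_b
\]
with real-analytic vector fields $a,b$. They are unique up to their order and the change $(a,b)\mapsto(fa,b/f)$, where $f$ has no zeros. Moreover, $\{H,p_a\}=\theta p_a$ and $\{H,p_b\}=-\theta p_b$ with $\theta$ analytic. In particular, a geodesic orthogonal to $a$ at one moment stays orthogonal to $a$.
\end{Theorem}

\subsection{Minimal geodesics and the kernel of the operator}

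From now on $M$ is closed, $\tM$ is its universal cover, and $o\in\tM$ is a base point. A \emph{line} is a geodesic of $\tM$ that minimises length on the whole of $\R$. A \emph{ray} is one that minimises on $[0,\infty)$.

\begin{Definition}
A free subgroup $\Phi\subset\pi_1(M)$ of rank two is \emph{stable} if its orbit map into $\tM$ is a quasi-isometric embedding and every quasi-geodesic with endpoints in $\Phi o$ stays within a distance of $\Phi o$ that depends only on its quasi-geodesic constants.
\end{Definition}

A group is \emph{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a Gromov hyperbolic space \cite{Osin}. If $\pi_1(M)$ has this property, it contains a stable subgroup. Indeed, it contains a hyperbolically embedded product of a free group of rank two and a finite group \cite[Theorem~2.24]{DGO}. Such a subgroup satisfies the condition on quasi-geodesics \cite[Theorem~2]{Sisto}, and is therefore also quasi-isometrically embedded.

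Let $\Phi$ be stable, and let $\partial^2\Phi$ be the set of pairs of distinct ends of its Cayley tree. Denote by $\G=\G(\Phi)\subset S\tM$ the set of $v$ for which $\gamma_v$ is a line at bounded distance from $\Phi o$. Each $v\in\G$ has a pair of ends $(v^-,v^+)\in\partial^2\Phi$.

\begin{Proposition}\label{prop}
The space $\G/\Phi$ is compact and connected, and $F=cH$ on $\G$ for a constant $c$. At every point of $M$, the operator $K-c\Id$ is indefinite or has rank at most one.
\end{Proposition}

\begin{Theorem}\label{thm:lines}
Every element of $\partial^2\Phi$ is the pair of ends of a line $\gamma$ along which $\dd F=c\,\dd H$. In particular, $K\dot\gamma=c\dot\gamma$.
\end{Theorem}

\subsection{Closed manifolds with a quadratic integral}

\begin{Theorem}\label{thm:rigid}
Let $(M,g)$ be a closed connected real-analytic Riemannian three-manifold with acylindrically hyperbolic fundamental group. Then every quadratic integral has the form
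\[
F=cH\pm\tfrac12p_V^2,
\]
where $c$ is a constant and $V$ is a Killing vector field, with at least one zero, on $M$ or on a double cover of $M$.
\end{Theorem}

\begin{Theorem}\label{thm:main}
A closed connected orientable three-manifold carries a real-analytic Riemannian metric with a nontrivial quadratic integral if and only if it is one of the following:
\begin{itemize}
\item a Seifert fibred manifold;
\item a manifold modelled on the geometry $\mathrm{Sol}$;
\item a connected sum of lens spaces and copies of $S^2\times S^1$.
\end{itemize}
\end{Theorem}

Thus the hyperbolic manifolds are excluded, and so are all irreducible manifolds that are not geometric, including the non-geometric graph manifolds.

\begin{Remark}
Let $M$ be orientable and not on the list, let $g$ be analytic, and let $U$ be a smooth potential. Then every integral of $H+U$ of degree at most two in the momenta is $\alpha(H+U)+\beta$ with constant $\alpha,\beta$. Indeed, the top homogeneous part of such an integral commutes with $H$, and the square of a nonzero linear integral would be a nontrivial quadratic one.
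\end{Remark}

\begin{Remark}
Analyticity is used essentially. We make no claim about metrics that are only smooth, or about integrals of higher degree.
\end{Remark}

\section{Proofs}

\subsection{Proof of Theorem \ref{thm:local}}

Fix $P\in M$, and let $\OO$ be the ring of real-analytic germs at $P$, a unique factorisation domain. In an analytic orthonormal frame, $\adj K$ is a symmetric matrix of generic rank one and nonpositive trace. Hence
\[
\adj K=-\rho\,k\,k^{\top},\qquad Kk=0,
\]
where the entries of $k\in\OO^3$ have no common factor, $\rho\in\OO$ and $\rho\ge0$. Over the field of fractions, $F$ is equivalent to a binary form whose discriminant is $\rho$ up to a square. By Gauss's lemma, $F$ factorises over $\OO$ whenever $\rho$ is a square in $\OO$. This holds if $\rho(P)\ne0$. We therefore assume $\rho(P)=0$, so that $\rank K(P)\le1$.

\medskip\noindent\textbf{Points of rank one.}
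Changing the sign of $F$ if necessary, we may assume that the nonzero eigenvalue $\kappa$ is positive. Take its eigenvector as the third vector of the frame. Then
\[
2F=\kappa p_3^2-\kappa^{-1}\rho\,\ell^2,\qquad \ell=k_2p_1-k_1p_2 .
\]
Write $\rho=\rho_0\rho_1^2$ with $\rho_0\ge0$ square-free. Every zero of $\rho_0$ is a zero of $\dd\rho_0$, so these zeros form a set of dimension at most one. Hence there are a unit vector $v\in\ker K(P)$ and a small $t$ with $\rho_0(\gamma_v(t))>0$.

Since $\dd\rho(P)=0$, we have $\dd F=0$ at $v$, and therefore at $\psi_tv$. Near $\psi_tv$ the function $F$ is a product of two analytic factors with nonzero differentials, and both must vanish at $\psi_tv$. As $F\circ\psi_t=F$, the germ of $F$ at $v$ is also a product of two factors vanishing at $v$. Each is of order one in $p_3$. So the equation $F=0$ has an analytic root $p_3(x,p_1,p_2)$, and $\rho\ell^2$ is a square. By unique factorisation, $\rho$ is the square of a germ in $(x,p_1,p_2)$. Fixing $p_1,p_2$ shows that it is a square in $\OO$.

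\medskip\noindent\textbf{Scalar points.}
Let $K(P)=0$. In normal coordinates $x$ centred at $P$, the term $F_0$ of $F$ of lowest order in $x$ is an integral of the Euclidean metric. It is therefore a quadratic form in $p$ and $x\times p$ \cite{Thompson}, and its degree in $x$ is one or two.

\emph{Degree two.} Here $\dd F=0$ on $T_PM$, and hence along all geodesics through $P$. In geodesic polar coordinates $K\partial_r=0$, so $F$ does not contain $p_r$. The coefficient of $p_r$ in $\{H,F\}=0$ gives $\partial_rF=0$. Thus $F$ is invariant under dilations, and
\begin{equation}\label{eq:cone}
F=F_0=Q(x\times p)
\end{equation}
for a constant quadratic form $Q$. Note that \eqref{eq:cone} holds for any quadratic integral whose operator vanishes to second order at $P$. Under our hypotheses, $Q$ is definite on no plane $x^\perp$. So $Q$ has at most one positive and at most one negative square, and is a product of two real linear forms.

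\emph{Degree one.} If $F_0$ had rank at most one everywhere, it would be $f(x)\ell(p)^2$ with $f,\ell$ linear, and this is not an integral. So $\adj K$ vanishes to order exactly two. As $\rho\ge0$, the order of $\rho$ is two and $k(P)\neq0$. Choose the third axis along $k(P)$. Then $F_0$ does not contain $p_3$, hence it does not contain $x_3$, and
\[
F_0=\ell(p_1,p_2)\,(x_1p_2-x_2p_1)
\]
with $\ell\ne0$ linear. This is the focus SS5 of \cite[Theorem~3]{Akpan}, multiplied by a line.

We have $\dd F=0$ on the plane $\Pi=\{\ell=0\}\subset T_PM$. If $v\in\Pi$ is not parallel to $k(P)$, then $K$ annihilates the independent vectors $\dot\gamma_v$ and $k$ along $\gamma_v$. Hence $\rho$ vanishes on the smooth surface $\exp\Pi$. Being nonnegative and of order two, $\rho$ is a positive unit times the square of a defining function of this surface. So $\rho$ is a square.

\medskip\noindent\textbf{Uniqueness.}
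Suppose that $F=f^mF'$, where $m\ge1$ and $f\in\OO$ is irreducible and does not divide $F'$. Then $\{H,F\}=0$ shows that $f$ divides $\{H,f\}$. So $f$ divides all its partial derivatives, which is impossible. Hence $p_a$ and $p_b$ are prime in $\OO[p]$. They are not proportional, since $K$ has generic rank two. This gives uniqueness, and the formulas for the brackets follow from $\{H,p_a\}p_b+p_a\{H,p_b\}=0$. \qed

\subsection{Proof of Proposition \ref{prop}}\label{sec:prop}

By stability, a quasi-geodesic with endpoints in $\Phi o$ follows the corresponding geodesic of the Cayley tree at a controlled distance. Given $v\in\G$, take two points of $\Phi o$ near $\gamma_v$ and far apart. Join them to their nearest points on $\gamma_v$, and join these along $\gamma_v$. The result is a $(3,0)$-quasi-geodesic. So each line of $\G$ follows the tree line with the same ends at a distance bounded independently of the line.

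Consequently $\G$ is closed, $\G/\Phi$ is compact, and the ends depend continuously on $v$. The pairs of ends of a closed $\psi$-invariant subset of $\G$ form a closed set. Limits of minimising segments show that every pair in $\partial^2\Phi$ occurs. They also show that every $x\in\tM$ is joined to every end by a ray at bounded distance from $\Phi o$.

Let $v_1,v_2\in\G$ with $v_1^+\ne v_2^+$, and put $\gamma_i=\gamma_{v_i}$. Let $\sigma^r_{12}$ be the unit speed path that runs backwards along $\gamma_1|_{[r,\infty)}$, follows a minimising segment from $\gamma_1(r)$ to $\gamma_2(r)$, and continues along $\gamma_2|_{[r,\infty)}$. The function $D(r)=2r-d(\gamma_1(r),\gamma_2(r))$ is nondecreasing. It is bounded, because the segments pass through a fixed compact set. With $\varepsilon(r)=\sup D-D(r)\to0$, we obtain
\begin{equation}\label{eq:almost}
d\bigl(\sigma^r_{12}(t),\sigma^r_{12}(t')\bigr)\ge|t-t'|-\varepsilon(r).
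\end{equation}
So the two jumps of $\dot\sigma^r_{12}$ tend to zero as $r\to\infty$. Every limit of $\Phi$-translates of these paths is a line of $\G$, and hence the distance from $\dot\sigma^r_{12}(t)$ to $\G$ tends to zero uniformly in $t$.

The function $F$ is even and is constant on each of the three pieces of the path. Therefore $F(v_1)=F(v_2)$, and $F=cH$ on $\G$.

Suppose that $\G$ is a disjoint union of nonempty closed $\Phi$-invariant sets $\G_1,\G_2$. They are $\psi$-invariant and at a positive distance from each other. Take $-v_1\in\G_1$ and $v_2\in\G_2$, translated so that $v_1^+\ne v_2^+$. For large $r$, the curve $\dot\sigma^r_{12}$ passes from $\G_1$ to $\G_2$ arbitrarily close to $\G$ and with arbitrarily small jumps. This is impossible, so $\G/\Phi$ is connected.

The velocity of any ray at bounded distance from $\Phi o$ accumulates on $\G$ modulo $\Phi$. Hence $F=cH$ on such a ray. At every point, the form $F-cH$ thus vanishes in infinitely many directions. A semidefinite form with this property has rank at most one. \qed

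\subsection{Proof of Theorem \ref{thm:lines}}\label{sec:lines}

We replace $F$ by $F-cH$ and put
\[
Y=\{|v|=1,\ F(v)=0\},\qquad \Sigma=\{|v|=1,\ \dd F(v)=0\}\subset Y .
\]
By homogeneity, $X_H$ and $X_F$ are independent on $Y\setminus\Sigma$, which is an analytic four-manifold.

Call a function $u$ on $\tM$ \emph{admissible} if it is a locally uniform limit of functions $d(x_n,\cdot)+C_n$, where $x_n\in\pi\G$ tends to infinity. Admissible functions are locally semiconcave. They form a $\Phi$-invariant family that is compact modulo constants. Where $u$ is differentiable, $-\nabla u$ is tangent to a ray at bounded distance from $\Phi o$, so
\begin{equation}\label{eq:HJ}
|\dd u|=1,\qquad F(\dd u)=0 .
\end{equation}
Let $\G_u$ be the set of $v\in\G$ with $u(\gamma_v(t))=u(\pi v)+t$ for all $t$. Every $v\in\G$ belongs to some $\G_u$: take the Busemann function of its backward ray. On $\G_u$ we have $v=\dd u(\pi v)$, and Mather's graph property \cite{Mather} gives
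\begin{equation}\label{eq:graph}
d(v,v')\le C\,d(\pi v,\pi v'),\qquad v,v'\in\G_u ,
\end{equation}
with $C$ depending only on $g$.

\begin{Lemma}\label{lem:cal}
The flow $\varphi$ preserves $\G_u$, and on $\G_u$ it preserves the function $u\circ\pi$ and both ends. Its orbits in $\G_u$ have compact closures.
\end{Lemma}

\begin{proof}
For $|\epsilon|\le\epsilon_0$, the function $H+\epsilon F$ is the Hamiltonian of a complete metric $g_\epsilon$, whose geodesic flow is $\psi_t\varphi_{\epsilon t}$. By \eqref{eq:HJ}, $u$ is $1$-Lipschitz for $g_\epsilon$. By semiconcavity, at every point there is a $g_\epsilon$-unit direction in which $u$ decreases at unit rate. So for $0<\lambda<1$ the function $u+\lambda d_\epsilon(x,\cdot)$ attains its minimum over any closed ball about $x$ on the boundary. Let $\lambda\to1$ and let the radius tend to infinity. We obtain a $g_\epsilon$-geodesic, defined on $(-\infty,0]$ and ending at $x$, along which $u$ grows at unit rate. Its momentum equals $\dd u$ at all its interior points, and also at $x$ if $u$ is differentiable there.

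Apply this to $x=\gamma_v(\tau)$, where $v\in\G_u$. We find that $\psi_{\tau-t}\varphi_{-\epsilon t}v$ lies in the graph of $\dd u$ for all $\tau\in\R$, $t\ge0$ and $|\epsilon|\le\epsilon_0$. These points fill the whole $\R^2$-orbit of $v$. On this orbit, $u\circ\pi$ has derivative $2H=1$ along $\psi$ and derivative $2F=0$ along $\varphi$. Hence $\gamma_{\varphi_sv}$ is a line. It stays within $|s|\max\|K\|$ of $\gamma_v$, so $\varphi_sv$ belongs to $\G_u$ and has the same ends as $v$. Finally, the vectors of $\G_u$ with given ends and a given value of $u$ form a compact set.
\end{proof}

\begin{Lemma}\label{lem:mu}
Let $\Lambda\subset\G$ be closed and invariant under $\Phi$ and $\psi$, and let every pair of ends occur in $\Lambda$. Then $\Lambda/\Phi$ carries an ergodic $\psi$-invariant probability measure $\mu$ with the following properties. (Its image in $SM$ is also denoted by $\mu$.)
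\begin{enumerate}
\item[(a)] For almost every $v$, the $\Phi$-orbit of $(v^-,v^+)$ is dense in $\partial^2\Phi$. Each single orbit occurs with probability zero.
\item[(b)] Let $A\subset SM$ be a closed $\psi$-invariant analytic set with $\mu(A)=1$. Then $A$ contains a connected $\psi$-invariant analytic submanifold $N$ with $\mu(N)=1$ and $\dim N\ge3$. If $A$ is also $\varphi$-invariant and $\Lambda\cap\Sigma=\varnothing$, then $N$ can be chosen with $\dim N\ge4$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose a continuous $\Phi$-equivariant map $f$ from $\tM$ to the Cayley tree. For $v\in\Lambda$, project $f(\gamma_v(t))$ to the tree line $(v^-,v^+)$ and average over $t\in[0,\tau]$. If $\tau$ is large, the resulting point moves forward under $\psi$ with speed between two positive constants. The vectors for which this point is a vertex form a compact cross-section of $\Lambda/\Phi$. Its return map factors onto the shift on bi-infinite reduced words. Lift the uniform Markov measure of this shift to an ergodic measure, and suspend. The resulting measure $\mu$ satisfies (a) and has positive entropy. So does its image in $SM$, because $\Lambda/\Phi\to SM$ is finite-to-one.

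Put $A_0=A$, and let $A_{i+1}$ be the set of points of $A_i$ near which $A_i$ is not an analytic submanifold of dimension $\dim A_i$. These sets are closed, subanalytic and of decreasing dimension \cite[Theorem~7.2]{BM}. They are preserved by every analytic flow that preserves $A$. By ergodicity, some component $N$ of some $A_i\setminus A_{i+1}$ has full measure.

For an ergodic measure of positive entropy, the conditional measures on the stable and on the unstable manifolds have no atoms \cite{LY}. So for almost every $v$, the set $N$ accumulates at $v$ inside each of the two local manifolds. Hence $T_vN$ contains a nonzero stable vector and a nonzero unstable vector. It also contains $X_H$, whose Lyapunov exponent is zero. Under the additional hypotheses it contains $X_F$ as well, which is independent of $X_H$ and has exponent zero.
\end{proof}

We prove the theorem in four steps. In the first three we assume that $\G\cap\Sigma=\varnothing$ and reach a contradiction.

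By Lemma~\ref{lem:cal} and \eqref{eq:graph}, $|X_F(v)|\le C|Kv|$ on $\G$, so $Kv\ne0$ there. Also $Kv\perp v$, since $F(v)=0$. Orient $\tM$ and put
\[
\nu(v)=\frac{v\times Kv}{|Kv|},\qquad P_v(t,s)=\pi\psi_t\varphi_sv .
\]
For $v\in\G$, the map $P_v$ is an immersion with unit normal $\nu$. By Lemma~\ref{lem:cal} and \eqref{eq:graph}, for $v,v'\in\G_u$ with $u(\pi v)=u(\pi v')$ we have
\begin{equation}\label{eq:inj}
P_v(t,s)=P_{v'}(t',s')\quad\Longleftrightarrow\quad t=t'\ \text{ and }\ \varphi_sv=\varphi_{s'}v' .
\end{equation}
The contradiction will come from the identity $\nu(-v)=\nu(v)$.

\medskip\noindent\textbf{Step 1. The closure of every $\varphi$-orbit in $\G$ contains a periodic orbit.}
Let $Z\subset\G_u$ be a minimal set in this closure, and suppose that $v\in Z$ is not periodic. By \eqref{eq:graph}, $\nu$ defines a Lipschitz vector field on the closed set $L=\pi\bigl(\bigcup_t\psi_tZ\bigr)$. Extend it to a locally Lipschitz field on $\tM$.

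By recurrence and \eqref{eq:inj}, the surface $P_v$ meets a short normal geodesic through $\pi v$ in two distinct points $x_0,x_1$. Number them so that the arc from $x_1$ to $x_0$ points along $\nu$. Join $x_0$ to $x_1$ by a smooth path $q(\tau)$, $0\le\tau\le1$, in the surface, and put
\[
q_\epsilon(\tau)=\exp_{q(\tau)}\bigl(\epsilon e^{A\tau}\nu\bigr).
\]
As $\nu$ is Lipschitz, $g(\nu,\dot q_\epsilon)\ge\epsilon e^{A\tau}(A-C)>0$ for large $A$ and small $\epsilon$. Close $q_\epsilon$ by the short geodesic from $q_\epsilon(1)$ to $q_\epsilon(0)$, which crosses the surface near $x_0$. After smoothing and a small perturbation we have an embedded closed curve $\beta$ that meets $L$ and satisfies $g(\nu,\dot\beta)>0$.

On a thin tubular neighbourhood $\beta\times D^2$, pull back a bump area form from $D^2$. With the appropriate sign, this gives a closed two-form $\omega$ that is nonnegative on the oriented planes $\nu^\perp$ along $L$, and positive on them along $\beta\cap L$. The function $m(w)=\int_\R\omega(\psi_tw,K\psi_tw)\,\dd t$ on $Z$ is therefore continuous, nonnegative and not identically zero. By minimality, $\int_0^Sm(\varphi_sv)\,\dd s\to\infty$ as $S\to\infty$.

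On the other hand, $H^2_c(\tM;\R)\cong H_1(\tM;\R)=0$, so $\omega=\dd\alpha$ with $\alpha$ compactly supported. By Stokes' theorem,
\[
\int_0^Sm(\varphi_sv)\,\dd s=\int_{\gamma_v}\alpha-\int_{\gamma_{\varphi_Sv}}\alpha .
\]
The right side is bounded, because a line spends a bounded time in the support of $\alpha$. This contradiction shows that $Z$ is a periodic orbit.

\medskip\noindent\textbf{Step 2. All orbits in $\G$ are periodic, with the same least period.}
By Step~1 there is a periodic $v_0\in\G$ whose pair of ends has a dense $\Phi$-orbit. Let $T$ be its least period. Lemma~\ref{lem:mu} applies to
\[
\Lambda=\{v\in\G:\varphi_Tv=v\},\qquad A=\{v\in Y\subset SM:\varphi_Tv=v\}.
\]
It gives $\dim N\ge4$. Hence $\varphi_T$ is the identity on a neighbourhood in $Y\setminus\Sigma$ of some point of $\Lambda$, first in $SM$ and then in $S\tM$. By analyticity it is the identity on a component of $Y\setminus\Sigma\subset S\tM$. Let $Y_0$ be the union of the $\Phi$-translates of this component. Since $\G/\Phi$ is connected, $\G\subset Y_0$.

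By \eqref{eq:inj}, the image of each $P_v$, $v\in\G$, is an embedded cylinder. Let $R_v$ be the annulus formed by its short normal geodesics along the circle $t=0$. If $v'\in\G$ is close to $v$, its least period is $n$ times that of $v$ for an integer $n$. The cylinder $P_{v'}$ then meets $R_v$ in an embedded closed curve that winds $n$ times round the annulus, so $n=1$. Thus the least period is locally constant on $\G$, and by connectedness it equals $T$.

\medskip\noindent\textbf{Step 3. An embedded Klein bottle.}
Take $v_1,v_2,v_3\in\G$ with distinct forward ends $\xi_i$ and geodesics $\gamma_i$. Put $u_i=\lim_{r\to\infty}(d(\gamma_i(r),\cdot)-r)$. Let $\sigma_{ij}=\sigma_{ij}^r$ be the paths of Section~\ref{sec:prop}, with $\sigma_{ji}$ the reverse of $\sigma_{ij}$. Parametrise them so that $\sigma_{ij}(t)=\gamma_i(-t)$ for $t\le-r$. Below, $o(1)$ refers to $r\to\infty$ and is uniform in $t$, and $\{i,j,k\}=\{1,2,3\}$. By \eqref{eq:almost}, $u_i(\sigma_{ij}(t))=t+o(1)$.

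Smooth out the two jumps of $\dot\sigma_{ij}$ and project to $Y_0$. This gives curves $W_{ij}\colon\R\to Y_0$ with
\[
d(W_{ij},\dot\sigma_{ij})=o(1),\qquad |\dot W_{ij}-X_H(W_{ij})|=o(1).
\]
We arrange that $W_{ij}=\dot\sigma_{ij}$ for $t\le-r-1$, and that $W_{ji}$ is $-W_{ij}$ traversed backwards. Put
\[
P_{ij}(t,s)=\pi\varphi_sW_{ij}(t),\qquad (t,s)\in\R\times\R/T\Z .
\]
The maps $P_{ij}$ and $P_{ji}$ have the same image.

We use the following compactness property. Let $r_n\to\infty$ and let $t_n$ be arbitrary. After translating by elements of $\Phi$ and passing to a subsequence, $u_i-t_n$ converges to an admissible $u$, and $P_{ij}(t_n+\cdot,\cdot)$ converges in $C^1_{\rm loc}$ to $P_v$, where $v\in\G_u$ and $u(\pi v)=0$. If $\sigma_{ik}(t_n)$ stays at a bounded distance from $\sigma_{ij}(t_n)$, the same holds for $P_{ik}$ with the same translations and the same $u$.

In particular, $u_i(P_{ij}(t,s))=t+o(1)$. By \eqref{eq:inj} and Step~2, each $P_v$ embeds $\R\times\R/T\Z$. Hence $P_{ij}$ is an embedding for large $r$. It is cooriented by the transverse field $\nu(\varphi_sW_{ij}(t))$. Since $\nu(-v)=\nu(v)$, the maps $P_{ij}$ and $P_{ji}$ give the same coorientation.

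Let $d_i(t)$ be the distance in $S\tM$ between the $\varphi$-orbits of $W_{ij}(t)$ and $W_{ik}(t)$. It vanishes for $t\le-r-1$. Since $\xi_j\ne\xi_k$, it is at least $1$ for $t\ge t_*$, where $t_*$ does not depend on $r$. As the two flows commute, Gronwall's inequality gives
\begin{equation}\label{eq:gron}
d_i(t')\le Ce^{C|t-t'|}\bigl(d_i(t)+o(1)\bigr).
\end{equation}
Fix a small $\delta>0$, then take $r$ large, and let $t_i$ be the largest $t$ with $d_i(t)=\delta$. By \eqref{eq:gron}, we can make $t_i$ as negative as we wish by choosing $\delta$ small. Also $d_i\ge\delta/C'$ on $[t_i-1,\infty)$ for a constant $C'$.

The parts $t\ge t_i-1$ of $P_{ij}$ and $P_{ik}$ are disjoint for large $r$. Otherwise the compactness property and \eqref{eq:inj} would give times $t\ge t_i-1$ with $d_i(t)\to0$.

Choose $v\in\G$ at distance $o(1)$ from $W_{ij}(t_i)$. By compactness of $\G/\Phi$, the annuli $R_v$ can be given a small width independent of $v$. On $|t-t_i|\le1$, both $P_{ij}$ and $P_{ik}$ are $O(\delta)$-close to $P_v$ in $C^1$, after shifts of the parameters. So they cross $R_v$ transversely in two disjoint circles, each a graph over its core. Let $R_i\subset R_v$ be the annulus between these circles.

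The parts $|t-t_i|>1$ of these two cylinders miss $R_i$, as the values of $u_i$ show. The cylinder $P_{jk}$ also misses $R_i$: it stays near the tree line $(\xi_j,\xi_k)$, while $R_i$ lies far out towards $\xi_i$. For the same reason the three annuli $R_i$ are disjoint.

The annuli $R_1,R_2,R_3$ and the parts of the three cylinders between them therefore form a closed embedded piecewise smooth surface. Near $R_i$, the field $\nu$ has almost the same direction on the two cylinders. It points into the thin gap between them on one cylinder and out of it on the other. So a coorientation continued across $R_i$ changes from $\nu$ to $-\nu$. This happens three times as we go round the surface, which is thus one-sided. But a closed embedded surface in a simply connected three-manifold is two-sided.

We conclude that $\G(\Phi)\cap\Sigma\ne\varnothing$ for every stable subgroup $\Phi$.

\medskip\noindent\textbf{Step 4. All pairs of ends occur.}
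The pairs of ends of the vectors in $\G\cap\Sigma$ form a closed, symmetric, $\Phi$-invariant set $E\subset\partial^2\Phi$. Suppose that $E\ne\partial^2\Phi$. Then there is a reduced word $w$ in the generators $x,y$ of $\Phi$ such that no tree line containing a segment labelled $w^{\pm1}$ has its ends in $E$.

Extend $w$ to a reduced word $w_1$ beginning and ending with $x$, and to a reduced word $w_2$ beginning and ending with $y$. There is no cancellation in reduced products of $w_1^{\pm1},w_2^{\pm1}$. So $\Phi'=\langle w_1,w_2\rangle$ is stable, and every tree line joining two of its ends contains $w^{\pm1}$. Then $\G(\Phi')\subset\G(\Phi)$ has the same constant $c=0$ and does not meet $\Sigma$. This contradicts Step~3. \qed

\subsection{Proof of Theorem \ref{thm:rigid}}\label{sec:rigid}

We first record a topological fact.
\begin{quote}
$(*)$ Let a finite cover of $M$ be given any Riemannian metric. Then it has no smooth line field such that a geodesic orthogonal to the field at one moment stays orthogonal to it.
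\end{quote}
Such a field would define a Riemannian foliation \cite{Reinhart}. By Carri\`ere's classification \cite{Carriere}, a further finite cover would be Seifert fibred or a torus bundle over the circle. Its fundamental group would be virtually polycyclic or have an infinite cyclic normal subgroup. Neither is possible for a subgroup of finite index in an acylindrically hyperbolic group \cite{Osin}.

By analyticity, either every point of $M$ is singular, or the singular points are nowhere dense.

\medskip\noindent\textbf{Every point is singular.}
If $K$ is scalar on an open set, then $\{H,F\}=0$ makes the scalar locally constant, and $F$ is trivial. Otherwise $F=\lambda H\pm\frac12p_V^2$ on some open set, with $\lambda$ and $V\ne0$ analytic. The form $H$ is irreducible, so $\{H,F\}=0$ gives
\[
\{H,p_V\}=\sigma H,\qquad \{H,\lambda\}=\mp\sigma p_V
\]
for some function $\sigma$ of the point. Thus $V$ is a conformal Killing field.

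In dimension three, conformal Killing fields are parallel sections of an analytic connection. So $V$ continues analytically to $\tM$, by the argument of \cite{Nomizu} and \cite[Theorem~4]{Akpan}, and the identities above persist. The trace-free part of $K$ determines $V$ up to sign. Hence $V$ descends to a connected cover $M'\to M$ of degree at most two.

The manifold $M'$ is not a sphere. By the Ferrand--Obata theorem \cite{Ferrand,Obata}, its conformal group preserves a metric $\hat g$ conformal to $g$. So $V$ is a Killing field for $\hat g$, and by $(*)$ it has a zero. The $\hat g$-geodesics issuing from this zero are orthogonal to $V$ and cover $M'$. Since $\nabla\lambda$ is a multiple of $V$, the function $\lambda$ is constant. Then $\sigma=0$, and $V$ is a Killing field for $g$. This is the assertion of the theorem.

\medskip
It remains to exclude the case in which $K$ has three distinct eigenvalues on a dense set. Fix a stable subgroup $\Phi$ and normalise $F$ so that $c=0$. Then $M_1=\{\rank K\le1\}$ is a proper analytic subset of $M$. By Theorem~\ref{thm:lines}, Lemma~\ref{lem:mu} applies to $\Lambda=\G\cap\Sigma$. Let $\mu$ be the resulting measure.

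A geodesic either lies in $M_1$ or meets it at isolated times. By ergodicity, either almost every geodesic lies in $M_1$, or $\mu(\pi^{-1}M_1)=0$.

\medskip\noindent\textbf{Almost every geodesic lies in $M_1$.}
The set $A=\{v\in\Sigma:\gamma_v\subset M_1\}$ is analytic, since it is cut out in $\Sigma$ by $\int_0^1|\adj K|^2(\gamma_v(t))\,\dd t$. Let $N\subset A$ be given by Lemma~\ref{lem:mu}. Where $\pi|_N$ has maximal rank, it maps an open piece of $N$ onto a submanifold $S\subset M_1$. The vectors of this piece are tangent to $S$, since $N$ is $\psi$-invariant. As $\dim N\ge3$, the submanifold $S$ is a surface, and the piece is open in its unit tangent bundle. Hence $S$ is totally geodesic.

In a complete analytic manifold, $S$ extends to a complete connected immersed totally geodesic surface \cite{Hermann}, which we again call $S$. We may assume that distinct points of $S$ have distinct tangent planes in $TM$, so that the immersion is injective outside a null set. By analyticity, $S$ lies in $M_1$ and its unit tangent vectors lie in $\Sigma$. The compact analytic set $M_1$ has finite area, and $S$ has bounded geometry. Therefore $S$ is closed. By analyticity again, all vectors of $N$ are tangent to $S$.

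We claim that $\chi(S)<0$. By Lemma~\ref{lem:mu}(a), for each $h\in\Phi$ there is an arc in $S$ of length at most $C|h|+C$ that lifts to an arc from the ball $B(o,C)$ to $B(ho,C)$. If $\chi(S)\ge0$, all covers of $S$ have polynomial growth, so arcs of length at most $n$ account for only polynomially many $h$. But $\Phi$ grows exponentially, which proves the claim.

Pass to a finite cover of $S$ that is oriented and two-sided. In Fermi coordinates, with $z$ the signed distance from $S$ and $p$ the momentum along $S$,
\begin{align*}
2H&=p_z^2+|p|^2+z^2R(p)+O(z^3),\\
2F&=\kappa\,p_z^2+2p_z\bigl(zB(p)+O(z^2)\bigr)+z^2D(p)+O(z^3).
\end{align*}
Here $B$ is a linear form and $R,D$ are quadratic forms on $S$, and the remainders do not contain $p_z$. The coefficient $\kappa$ does not depend on $z$, because $F$ is constant along the normal geodesics. Let a dot denote the derivative along the geodesic flow of $S$. The terms of second order in $(z,p_z)$ in $\{H,F\}=0$ give
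\[
\dot\kappa=-2B,\qquad \dot B=\kappa R-D,\qquad \dot D=2RB .
\]
So $B^2-\kappa D$ is a quadratic integral on $S$. Since $\chi(S)<0$, it is a constant multiple of $|p|^2$ \cite{Kol}.

We show that $S$ contains no scalar point. Suppose that $\kappa(P)=0$. At $P$ the form $B^2-\kappa D$ has rank at most one, so it vanishes identically on $S$. This means that
\begin{equation}\label{eq:kappa}
\dd\kappa\otimes\dd\kappa=4\kappa D .
\end{equation}
Hence $\dd\kappa$ and $B$ vanish at $P$, and $K$ vanishes to second order there. By \eqref{eq:cone}, $F=Q(x\times p)$ in normal coordinates in which $S=\{x_3=0\}$. Since $K$ annihilates $TS$, the form $Q$ involves only its first two arguments. The quadratic Taylor term of $\kappa$ is then $2Q(x_2,-x_1)$. By \eqref{eq:kappa}, this term divides the squares of its partial derivatives, so it has rank at most one. Thus $\rank K\le1$ near $P$, a contradiction.

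So $\kappa\ne0$ on $S$, and near $S$ it continues to a simple eigenvalue of $K$. Let $E$ be the analytic plane field orthogonal to the corresponding eigenvector. It is $K$-invariant, and $E=TS$ along $S$. For an isothermal coordinate $\zeta$ on $S$, extend $\partial_{\bar\zeta}$ to an analytic null section $Z$ of $E\otimes\mathbb C$, and put $w=g(KZ,Z)$. The function $w$ represents the trace-free part of $K|_E$, so $w\not\equiv0$.

The equation $\{H,F\}=0$ implies $g((\nabla_ZK)Z,Z)=0$. The $E$-component of $\nabla_ZZ$ is orthogonal to $Z$, so it equals $\alpha Z$ for some function $\alpha$. Therefore
\[
Z(w)=2\alpha w .
\]
Also $Z(z)=\beta z$ for some function $\beta$, because $Z$ is tangent to $S$. Write $w=z^mw_m+O(z^{m+1})$ with $w_m\not\equiv0$. Then on $S$
\[
\partial_{\bar\zeta}w_m=(2\alpha-m\beta)\,w_m .
\]
Locally, $w_m$ is thus a holomorphic function times a function without zeros. Its zeros are isolated and have positive index. But $w_m\,\dd\bar\zeta^2$ is a global section of a complex line bundle of degree $2\chi(S)<0$. This is a contradiction.

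\medskip\noindent\textbf{The case $\mu(\pi^{-1}M_1)=0$.}
Since $Kv=0$ on $\Sigma$, the set $\Sigma$ has at most two points over each point of $M\setminus M_1$. Lemma~\ref{lem:mu}(b) with $A=\Sigma$ shows that $K$ is degenerate on an open set, so $\det K\equiv0$. By Proposition~\ref{prop}, Theorem~\ref{thm:local} applies. On a cover of degree at most two, the fields $a$ and $b$ are globally defined up to local factors without zeros.

By $(*)$, the field $a$ has a zero $P\in\tM$. All geodesics from $P$ are orthogonal to $a$. By the first variation formula, $d(P,\cdot)$ is constant along the integral curves of $a$. The zeros of $a$ are invariant under a cocompact group, so these curves have uniformly bounded diameter in $\tM$. The same holds for $b$.

Put $\Sigma_0=\{p_a=p_b=0\}\subset SM$. Over $M\setminus M_1$ this set coincides with $\Sigma$ and is a double covering. By Theorem~\ref{thm:local}, locally
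\begin{equation}\label{eq:transport}
p_a\circ\psi_t=f_t\,p_a,\qquad p_b\circ\psi_t=f_t^{-1}p_b
\end{equation}
with $f_t$ nowhere zero. Hence $\Sigma_0$ is $\psi$-invariant, and $\Delta=\{p_a,p_b\}^2$ is a well-defined invariant function on it. It equals a constant $\Delta_0$ almost everywhere. Apply Lemma~\ref{lem:mu}(b) to $\{v\in\Sigma_0:\Delta(v)=\Delta_0\}$. It shows that $\Delta=\Delta_0$ on a neighbourhood in $\Sigma_0$ of almost every $v$.

Suppose that $\Delta_0\ne0$. The set $\Sigma_0\cap\{\Delta\ne0\}$ is an analytic three-manifold, and $\Delta\equiv\Delta_0$ on one of its components $N_0$. So $N_0$ is open and closed in $\Sigma_0$. Over a point of $M_1$, the vectors $a,b$ are dependent, and the fibre of $\Sigma_0$ is a great circle or a sphere. The bracket $\{p_a,p_b\}$ is linear in $v$, so it vanishes somewhere on this connected fibre. Hence $N_0$ lies over $M\setminus M_1$. Its projection is open and compact, so $M_1=\varnothing$. This contradicts the existence of a zero of $a$.

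Suppose that $\Delta_0=0$. Near almost every $v$, the Hamiltonian fields of $H$, $p_a$ and $p_b$ are tangent to $\Sigma_0$ and span its tangent spaces. By \eqref{eq:transport}, $\psi_t$ permutes the orbits of $X_{p_a}$ in $\{p_a=0\}$. These orbits project to integral curves of $a$. So two vectors on one such orbit generate geodesics at a bounded distance from each other in $\tM$, and the same is true for $b$. Therefore all vectors of $\Sigma_0$ near $v$ generate geodesics at a bounded distance from $\gamma_v$. It follows that the pair of ends takes only countably many values on a set of full measure, contrary to Lemma~\ref{lem:mu}(a). \qed

\subsection{Proof of Theorem \ref{thm:main}}

\noindent\textbf{Necessity.}
By \cite[Theorem~5.6]{MO}, the group $\pi_1(M)$ is acylindrically hyperbolic, or has an infinite cyclic normal subgroup, or is virtually polycyclic. In the last two cases $M$ is Seifert fibred or a Sol manifold, by the geometrisation and Seifert fibre space theorems; see \cite{AFW}.

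In the first case, Theorem~\ref{thm:rigid} gives a Killing field $V\not\equiv0$ with a zero. It is defined on $M$, or on a double cover whose deck transformation sends $V$ to $-V$. The closure of its flow is a torus that fixes a point, so it embeds in $SO(3)$ and is a circle. The deck transformation preserves no orbit, since it would have a fixed point on such an orbit. Hence the orbits descend to $M$ with the same local structure.

We now argue as Raymond does for circle actions \cite{Raymond}. As $M$ is orientable, the orbit space is a compact surface whose boundary corresponds to the zeros of $V$, with finitely many interior points corresponding to exceptional orbits. The boundary is nonempty. Cut the surface along disjoint arcs that end on the boundary and avoid the exceptional points, so as to obtain discs with at most one exceptional point each.

The preimages of the arcs are two-spheres. Cut $M$ along them and cap off with balls carrying the rotation action. Each resulting manifold is a union of two solid tori, one about the circle of fixed points and one about an interior orbit. So $M$ is a connected sum of lens spaces and copies of $S^2\times S^1$.

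\medskip\noindent\textbf{Sufficiency.}
A closed orientable Seifert manifold is modelled on $S^3$, $\R^3$, $S^2\times\R$, $\mathbb H^2\times\R$, $\mathrm{Nil}$ or $\widetilde{SL}_2(\R)$. In each case the deck group preserves, up to sign, a unit Killing field $V$ \cite[Section~4]{Scott}. This is a Hopf field in the first case, a parallel field in the second, and the vertical field in the others. The integral $p_V^2$ descends to $M$.

On $\mathrm{Sol}$, with the metric $e^{2z}\dd x^2+e^{-2z}\dd y^2+\dd z^2$, take $F=p_xp_y$. The orientation-preserving isometries are generated by the left translations and the maps $(x,y,z)\mapsto(-x,-y,z)$ and $(x,y,z)\mapsto(y,x,-z)$. All of them preserve $F$.

Every lens space, and also $S^2\times S^1$, has an effective circle action with fixed points. Equivariant connected sums at fixed points give such an action on each manifold of the third class. A smooth circle action is equivalent to an analytic one \cite{Illman}. Averaging an analytic metric makes its generator $V$ a Killing field, and $p_V^2$ is a nontrivial quadratic integral. \qed

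\end{document}
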